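\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[The circular law for stationary fields]{The Eigenvalue Distribution of a Non-Hermitian Stationary Matrix: From the Zero-One Law to the Circular Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{assump}{Assumption A-\hspace{-0.15cm}}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
Let $(X(i,j))$ be a stationary random field on $\ZZ^2$ with finite variance, and form the non-Hermitian matrix
$$
M_n=\frac1{\sqrt n}\big(X(i,j)\big)_{1\le i,j\le n}.
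$$
Suppose that the field takes countably many values and has a trivial tail $\sigma$-field.

We prove that the empirical distribution of the complex eigenvalues of $M_n$ converges in probability to a limit which depends only on the covariance. For uncorrelated entries of unit variance, the limit is the circular law. No mixing rate, density or higher moment is required. The result extends to local functions of i.i.d.\ fields and of extremal Gibbs fields with any state space, and to deterministic perturbations of $M_n$.

The proof controls the small singular values of $M_n-z$ by resampling the field in boxes of fixed size.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{The model}
Let $(\omega(u),\,u\in\ZZ^2)$ be a stationary field which obeys Kolmogorov's zero-one law, and let $X(u)$ be a square integrable function of the values of $\omega$ near $u$. We study
$$
M_n=n^{-1/2}X_n+A_n,\qquad X_n=\big(X(i,j)\big)_{1\le i,j\le n},
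$$
where $A_n$ is deterministic. If $\omega$ takes countably many values, nothing else is assumed about it. Otherwise we add an absolute continuity condition which holds for all i.i.d.\ fields and all Gibbs fields.

\subsubsection*{The main results}
Hachem, Loubaton and Najim \cite{HLN} found the limiting spectrum of the Gram matrix $M_nM_n^*$ when $X$ is a Gaussian linear field and $A_n$ is Toeplitz. We show that their equations govern the whole class above, and that they determine the eigenvalues of $M_n$ itself. Theorem \ref{main} states that the empirical eigenvalue distribution of $M_n$ converges when $A_n$ is Toeplitz or zero. In particular, \emph{the circular law holds for every stationary field with countably many values, trivial tail, and uncorrelated entries of unit variance}. Theorem \ref{univ} states that, for general $A_n$, two fields with the same covariance give asymptotically the same eigenvalue distribution.

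\subsubsection*{Motivations}
Stationary fields are the basic model of dependent entries, from radio channels to lattice spin systems. By Girko's formula, the eigenvalues of $M_n$ are determined by $\log|\det(M_n-z)|$, and the difficulty is to control the small singular values of $M_n-z$. This is usually done by exposing one row independently of the others. Here a row may be a function of the other rows, and there is no rate of mixing. We use instead a \emph{move}: the field is resampled in a box of fixed size, conditionally on the outside. A move preserves the law of $M_n$, and this is exploited in three ways.

First, we reveal strips of rows in random order and count the influential ones both forwards and backwards in time. This shows that approximate null vectors are spread out, except in a few directions. These directions do not depend on $z$, so they become harmless after averaging over $z$.

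Second, a move does not change the mean of the regularized log-determinant. This bounds the number of moderately small singular values.

Third, distant moves in one strip form a discrete cube, on which the minors of $M_n-z$ are polynomials of bounded degree. Such polynomials are insensitive to most moves, and this bounds the resolvent.

\subsubsection*{About the literature}
For Hermitian and Gram matrices, the Gaussian results of \cite{BKV,HLN} were extended to functions of i.i.d.\ fields by Banna, Merlev\`ede and Peligrad \cite{BMP}; see also \cite{PP}. Section \ref{sec:sing} is a comparison argument of the same kind.

For i.i.d.\ entries, the circular law was proved under a second moment by Tao and Vu \cite{TV}, after work of Ginibre, Girko, Bai and others surveyed in \cite{BC}. It is also known for unconditional log-concave matrices \cite{AC} and for exchangeable entries \cite{ACW}. Variance profiles \cite{CHNR,HS}, band matrices \cite{Han} and Gaussian matrix polynomials \cite{CKMYZ} have been treated by using the independence present in these models. The closest work is that of Alt and Kr\"uger \cite{AK}, who obtain a local law for correlated entries. They assume moments of all orders, a quantitative decay of dependence, a covariance bounded from below, and a bound on the least singular value, which they derive from a conditional density. We need none of these hypotheses.

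Several tools are borrowed. The separation of compressible vectors comes from \cite{RV} and its predecessors, and exchangeable pairs are due to Stein. Counting backwards is Seidel's method \cite{Sei}. Lemma \ref{middle} is a discrete relative of the regularity estimates in \cite{CS}. Lemma \ref{cube} belongs to polynomial Littlewood--Offord theory \cite{CTV,RaV}.

\subsubsection*{Disclaimer}
Convergence is proved in probability and without a rate. The absolute continuity condition (A-\ref{ac}) is used only in Lemma \ref{insens}; we do not know whether it can be dropped for uncountable state spaces.

\section{Assumptions and useful results}

\subsection{Notations and assumptions}

\begin{assump}\label{tail}
The field $(\omega(u),\,u\in\ZZ^2)$ takes values in a standard Borel space and is stationary. Its tail $\sigma$-field $\bigcap_{Q\ \mathrm{finite}}\sigma(\omega(u),\,u\notin Q)$ is trivial.
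\end{assump}

\begin{assump}\label{loc}
There are an integer $r_0\ge0$ and a measurable complex function $\varphi$ such that $X(u)=\varphi\big(\omega(u+w),\,|w|_\infty\le r_0\big)$. The variance of $X(0)$ is finite and nonzero.
\end{assump}

\begin{assump}\label{ac}
For every finite $Q$, the conditional law of $\omega_Q=(\omega(u),\,u\in Q)$ given $\omega_{Q^c}$ is a.s.\ absolutely continuous with respect to the law of $\omega_Q$.
\end{assump}

Assumption (A-\ref{ac}) is automatic when the state space is countable. We write $\|\cdot\|$ for the Euclidean and spectral norms, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The matrices $A_n$ satisfy one of the next two conditions, the second of which implies the first.

\begin{assump}\label{hs}
$A_n$ is deterministic and $\sup_n n^{-1}\|A_n\|_2^2<\infty$.
\end{assump}

\begin{assump}\label{toep}
$A_n=(\hat\psi(i-j))$, where $\psi(t)=\sum_{j\in\ZZ}\hat\psi(j)e^{2\pi\ii jt}$ and $\sum_j|\hat\psi(j)|<\infty$.
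\end{assump}

We say that $X$ has spectral density $f\in L^1([0,1]^2)$ if
$$
\mathrm{cov}(X(k),X(0))=\iint e^{-2\pi\ii(k_1s-k_2t)}f(s,t)\,ds\,dt,\qquad k\in\ZZ^2.
$$
The empirical distributions of the eigenvalues and of the singular values of a square matrix $K$ are denoted by $\mu_K$ and $\nu_K$. If $K$ has $n$ columns, let $s_1(K),\dots,s_n(K)$ be the eigenvalues of $(K^*K)^{1/2}$, and put
$$
N(K,\eta)=\#\{k:\ s_k(K)\le\eta\},\qquad
\ell(K,\eta)=\sum_k\log^+\frac{\eta}{s_k(K)}=\int_0^\eta N(K,t)\frac{dt}t .
$$
We write $[n]=\{1,\dots,n\}$, and ``w.h.p.'' for ``with probability tending to one''. The positive constants $c,C$ do not depend on $n$ and may change from line to line.

\begin{lemma}\label{ergodic}
Let $\xi(u)$, $u\in\ZZ^2$, be the translates of a centered integrable function of a field satisfying (A-\ref{tail}). The average of $\xi$ over a finite set tends to $0$ in $L^1$ as the cardinality of the set grows. Moreover
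$$
\EE\sup_{|a_i|,|b_j|\le1}\Big|\sum_{i,j\le n}\xi(i,j)a_ib_j\Big|=o(n^2).
$$
\end{lemma}

\begin{proof}
By approximation in $L^1$, we may suppose that $\xi(0)$ is bounded and depends on finitely many sites. By reverse martingale convergence, its conditional mean given the outside of a growing box tends to $0$. Thus covariances tend to $0$, which gives the first claim. Likewise
$\EE\,\xi(i,j)\overline{\xi(i',j)}\xi(i',j')\overline{\xi(i,j')}\to0$ as $\min(|i-i'|,|j-j'|)\to\infty$. The matrix $\xi_n=(\xi(i,j))_{i,j\le n}$ therefore satisfies $\EE\|\xi_n\|^4\le\EE\Tr(\xi_n\xi_n^*)^2=o(n^4)$. The supremum is at most $n\|\xi_n\|$.
\end{proof}

\subsection{A short review of the Gaussian case}
Let $U(u)$ be independent standard complex Gaussian variables, let $h\in\ell^1(\ZZ^2)$, and put
\begin{equation}\label{gauss}
Z(u)=\sum_kh(k)U(u-k),\qquad \Phi(s,t)=\sum_kh(k)e^{2\pi\ii(k_1s-k_2t)}.
\end{equation}
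The field $Z$ has spectral density $f=|\Phi|^2$. Let $Z_n=(Z(i,j))_{i,j\le n}$.

\begin{theo}[Gaussian entries, {\cite[Theorem 4.2]{HLN}}]\label{hln}
Under (A-\ref{toep}), the measure $\nu_{n^{-1/2}Z_n+A_n}$ converges in probability to a non-random probability measure $\nu_{f,\psi}$. For $\mathrm{Im}\,\zeta>0$ one has $\int(x^2-\zeta)^{-1}\nu_{f,\psi}(dx)=\int_0^1\pi(s)\,ds$, where $(\pi,\tilde\pi)$ is the unique solution, among the Stieltjes kernels of \cite{HLN}, of
\begin{align*}
\frac1{\pi(s)}&=-\zeta\Big(1+\int f(s,\cdot)\tilde\pi\Big)+\frac{|\psi(s)|^2}{1+\int f(\cdot,s)\pi},\\
\frac1{\tilde\pi(s)}&=-\zeta\Big(1+\int f(\cdot,s)\pi\Big)+\frac{|\psi(s)|^2}{1+\int f(s,\cdot)\tilde\pi}.
\end{align*}
\end{theo}

\section{The limiting distribution of the singular values}\label{sec:sing}

\begin{theo}[stationary entries, the singular values]\label{sing}
Assume (A-\ref{tail}) and (A-\ref{loc}). Then $X$ has a spectral density $f$, and the following holds for each $z\in\C$.
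\begin{enumerate}
\item Under (A-\ref{toep}), $\nu_{M_n-z}$ converges in probability to
$\nu_{f,\psi-z}:=\lim\nu_{|\Phi|^2,\psi-z}$, where $\Phi$ runs through trigonometric polynomials with $|\Phi|^2\to f$ in $L^1$.
\item Under (A-\ref{hs}), let $M_n'$ be built from $A_n$ and a second such field with the same $f$. Then $\nu_{M_n-z}-\nu_{M'_n-z}\to0$ weakly in probability.
\end{enumerate}
\end{theo}

\subsection{Proof of Theorem \ref{sing}}
Fix a non-real $\zeta$. For an $n\times n$ matrix $W$, put $K=n^{-1/2}W+A_n-z$ and
$$
G=\begin{pmatrix}-\zeta&K\\K^*&-\zeta\end{pmatrix}^{-1},\qquad m(W)=\frac1{2n}\Tr G.
$$
Thus $m(W)$ is the Stieltjes transform of the symmetrization of $\nu_K$.

\begin{lemma}\label{compare}
The field $X$ has a spectral density $f$. If $h$ has finite support and $g:\C\to\mathbb R$ is smooth, then
$$
\limsup_n\big|\EE g(m(X_n))-\EE g(m(Z_n))\big|\le C\,\big\|f-|\Phi|^2\big\|_{L^1},
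$$
where $C$ depends only on $g$ and $\zeta$.
\end{lemma}

\begin{proof}
Centering $X$ is a rank one perturbation and changes $m$ by $O(1/n)$, so let $\EE X(0)=0$. Put
$$
Y(u)=X(u)-\EE\big[X(u)\,\big|\,\omega(w),\ |w-u|_\infty>\rho\big].
$$
Then $\epsilon_\rho=\|X(0)-Y(0)\|_{L^2}\to0$ as $\rho\to\infty$. The sequence $c_\rho(k)=\EE Y(k)\overline{X(0)}$ vanishes for $|k|_\infty>\rho+r_0$, so the cross-spectral measure of $(Y,X)$ has a density $f_\rho$. By Cauchy--Schwarz, this measure is within $\epsilon_\rho\|X(0)\|_{L^2}$ of the spectral measure of $X$ in total variation. Hence $f$ exists, and $f_\rho\to f$ in $L^1$.

Let $\Psi=g\circ m$, and let $\partial_u,\bar\partial_u$ be the complex derivatives in the entry $u$. The partial derivatives of $\Psi$ of order $k=1,2,3$ are $O(n^{-1-k/2})$, and $\|\nabla\Psi\|_2=O(1/n)$. For $u=(i,j)$ and $w=(i',j')$, differentiating the resolvent twice gives
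\begin{align}
|\partial_u\partial_w\Psi|&\le Cn^{-2}\big(|G_{n+j,i'}|+|G_{n+j',i}|\big)+Cn^{-3},\label{holo}\\
\partial_u\bar\partial_w\Psi&=n^{-2}\sum_{l=1}^4P^l_{i'i}\tilde P^l_{jj'}+O(n^{-3}).\label{mixed}
\end{align}
Here $P^l,\tilde P^l$ are bounded multiples of diagonal blocks of $G$, $G^2$ or their adjoints. They do not depend on $u,w$, and their norms are at most $C$.

Take $Z$ independent of $\omega$ and $W=X_n\sin\theta+Z_n\cos\theta$. Then
\begin{equation}\label{interp}
\frac{d}{d\theta}\EE\Psi(W)=2\re\sum_u\EE\big(X(u)\cos\theta-Z(u)\sin\theta\big)\partial_u\Psi(W).
\end{equation}
Replacing the factor $X(u)$ by $Y(u)$ costs $O(\epsilon_\rho)$. Write $w\sim u$ if $|w-u|_\infty\le\rho+r_0$, and let $W^u$ be obtained from $W$ by setting $X(w)=0$ for $w\sim u$. Then $\EE Y(u)\partial_u\Psi(W^u)=0$. With $\xi=\sum_{w\sim u}|X(w)|$, Taylor's formula gives
$$
\partial_u\Psi(W)-\partial_u\Psi(W^u)=\sin\theta\sum_{w\sim u}\big(X(w)\partial_w+\overline{X(w)}\bar\partial_w\big)\partial_u\Psi(W)+O\Big(\frac{\xi\min(1,\xi/\sqrt n)}{n^2}\Big).
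$$
Multiply by $Y(u)$, sum over $u$ and take expectations. The remainder contributes $o(1)$ by dominated convergence. The entries of $G$ in \eqref{holo} are bounded and their average modulus is $O(n^{-1/2})$. Since $Y(u)X(w)$ is uniformly integrable, these terms contribute $o(1)$ too. In the terms \eqref{mixed}, Lemma \ref{ergodic}, applied for each value of $u-w$, replaces $Y(u)\overline{X(w)}$ by $c_\rho(u-w)$. Therefore
$$
\sum_u\EE X(u)\partial_u\Psi(W)=\sin\theta\iint f_\rho\,\chi+O(\epsilon_\rho)+o(1),
$$
where $\chi(s,t)=\EE\sum_l(e_s^*P^le_s)(e_t^*\tilde P^le_t)$ and $e_s=n^{-1/2}(e^{-2\pi\ii ks})_{k\le n}$. Note that $|\chi|\le C$. The same computation for $Z$ gives $\cos\theta\iint|\Phi|^2\chi+o(1)$. All errors are uniform in $\theta$. Integrate \eqref{interp} over $[0,\pi/2]$, and let $n$ and then $\rho$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
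The expected second moments of all the measures involved are bounded, so it is enough to treat Stieltjes transforms. Let $m_n^\Phi=\EE m(Z_n)$. The Gaussian Poincar\'e inequality gives $\mathrm{var}\,m(Z_n)\to0$. Lemma \ref{compare}, applied to the real part, the imaginary part and the squared modulus, yields
$$
\limsup_n\EE|m(X_n)-m_n^\Phi|^2\le C\big\|f-|\Phi|^2\big\|_{L^1}.
$$
The right side can be made arbitrarily small by approximating $\sqrt f$ in $L^2$. This proves (2). Under (A-\ref{toep}), $m_n^\Phi$ has a limit by Theorem \ref{hln}. The same inequality shows that these limits are Cauchy as $|\Phi|^2\to f$, and (1) follows.
\end{proof}

\section{The small singular values}

In this section $z$ is uniformly distributed on a fixed disc $\DD$ and independent of everything else. We put $B=M_n-z$. This matrix is a.s.\ invertible, and $\|B\|_2^2\le Cn$ w.h.p.\ by Lemma \ref{ergodic}.

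\begin{theo}[stationary entries, integrability of the logarithm]\label{small}
Assume (A-\ref{tail})--(A-\ref{hs}). For every $\epsilon>0$,
$$
\lim_{\eta\to0}\limsup_n\PP\{\ell(B,\eta)>\epsilon n\}=0.
$$
\end{theo}

\subsection{Local moves}
Resample $\omega$ in a square $Q$ from its conditional law given $\omega_{Q^c}$. If $Q$ is large enough, this changes $X$ with positive probability, for otherwise $X(0)$ would be tail measurable. Fix such a $Q$, placed so that its $r_0$-neighbourhood is $\{0,\dots,L-1\}^2$. Fix $b$ such that the change of $X$ has norm in $(0,b]$ with positive probability.

The \emph{move at $u$} resamples $\omega$ in $u+Q$, and is cancelled if the change of $X$ has norm larger than $b$. This change is an $L\times L$ matrix $\Delta_u$ with $\|\Delta_u\|\le b$. Given $\omega$ outside $u+Q$, the configurations before and after the move form an exchangeable pair. All moves start from $\omega$ and are driven by an auxiliary i.i.d.\ field. Together with $\omega$ this field still satisfies (A-\ref{tail}), so Lemma \ref{ergodic} applies to functions of $\Delta_u$.

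Put $n'=n-L+1$. For $j\in[n']$, let $E_j:\C^n\to\C^L$ extract the coordinates $j,\dots,j+L-1$. The move at $(i,j)\in[n']^2$ adds $n^{-1/2}E_i^*\Delta_{ij}E_j$ to $B$. A set $S\subset[n']$ is called \emph{$\delta$-full} if $|S|\ge n'-\delta n$.

\begin{lemma}\label{dicho}
For every $\delta>0$ there is $\epsilon>0$ such that the following holds w.h.p., simultaneously for all $\tau\ge0$ and all positive semidefinite $L\times L$ matrices $\alpha_i,\beta_j$. Put $q_{ij}(D)=\Tr(\beta_jD^*\alpha_iD)$, and suppose that $q_{ij}(\Delta_{ij})\le\tau^2$ for all but $\epsilon n^2$ pairs in $[n']^2$. Then there are a unit vector $a\in\C^L$ and a $\delta$-full set $S$ such that
$$
\max_{i\in S}a^*\alpha_ia\le C\tau\qquad\text{or}\qquad\max_{j\in S}a^*\beta_ja\le C\tau .
$$
\end{lemma}

\begin{proof}
In the support of the law of $\Delta_0$, choose a basis $D_1,\dots,D_d$ of the span of this support. Each set $O_k=\{D_k+\sum_lt_lD_l:\ \sum_l|t_l|<1/2\}$ contains $\Delta_0$ with probability at least some $p>0$. Let $\mathcal P_k$ be the set of pairs with $q_{ij}(D_k)=\max_lq_{ij}(D_l)>4\tau^2$. Since $q_{ij}^{1/2}$ is a seminorm, $q_{ij}(\Delta_{ij})>\tau^2$ whenever $(i,j)\in\mathcal P_k$ and $\Delta_{ij}\in O_k$.

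For fixed $i$, the condition $(i,j)\in\mathcal P_k$ says that $\beta_j$ lies in an intersection of $d$ half-spaces. Such intersections form a class of finite Vapnik--Chervonenkis dimension. By Dudley's theorem \cite{Dud}, for each $\gamma>0$ this class has a $\gamma$-net of bounded size in $L^1$ of any probability measure. Use the empirical measure of the $\beta_j$, and group the indices $i$ by the nearest element of the net. Then $\mathcal P_k$ differs by at most $\gamma n^2$ pairs from a disjoint union of a bounded number of rectangles. Lemma \ref{ergodic} shows that, w.h.p.\ and for all choices of the data, at least $p|\mathcal P_k|-3\gamma n^2$ pairs of $\mathcal P_k$ have $\Delta_{ij}\in O_k$.

For small $\gamma$ and $\epsilon$, it follows that $q_{ij}(D_1)\le4\tau^2$ for all but $\delta^2n^2$ pairs. So there is a $\delta$-full set of indices $i$, for each of which this bound holds on a $\delta$-full set of $j$. If $\|D_1^*\alpha_iD_1\|\le\tau$ for all these $i$, take $a$ proportional to a nonzero column of $D_1$. If this fails for one of them, a top eigenvector $a$ of $D_1^*\alpha_iD_1$ gives the second alternative.
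\end{proof}

\subsection{Compressible vectors}
Let $F_{a,S}$ be the matrix with rows $a^*E_j$, $j\in S$. It satisfies $\|F_{a,S}\|\le\sqrt L\|a\|$. A vector $v$ is thought of as compressible if $F_{a,S}v$ is small for some unit $a$ and some $\delta$-full $S$. This includes sparse vectors and Fourier modes.

\begin{lemma}\label{filter}
For every $\delta>0$ there is $\kappa>0$ such that $N(F_{a,S},\kappa)\le2\delta n$ for all large $n$, all unit $a$ and all $\delta$-full $S$.
\end{lemma}

\begin{proof}
The matrix $F_{a,S}$ is a circulant with at most $\delta n+L$ rows deleted. The singular values of the circulant are the values of $|p|$ at the $n$-th roots of unity, where $\deg p<L$ and $\max_{|x|=1}|p(x)|\ge1$. For $|x|=1$ and $\lambda=|\lambda|e^{\ii\theta}$ we have $|x-\lambda|\ge\frac12(1+|\lambda|)|x-e^{\ii\theta}|$. Factoring $p$ gives $|p(x)|\ge\prod_k\frac12|x-e^{\ii\theta_k}|$, where the $\theta_k$ are the arguments of its roots. So $|p|>\kappa$ outside at most $L$ arcs of total normalized length $\delta/2$.
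\end{proof}

Let $\Lambda=\EE\Delta_0^*\Delta_0\ne0$. Since $\Delta_u$ is bounded and vanishes on $\ker\Lambda$, there is $C_0\ge1$ such that $\Delta_u^*\Delta_u\le C_0\Lambda$ a.s. For $\cJ\subset[n']$, put
$$
T_\cJ v=(\Lambda^{1/2}E_jv)_{j\in\cJ}.
$$

\begin{lemma}\label{incomp}
There are $\delta>0$ and a random set $\cJ\subset[n']$, not depending on $z$ and with $\EE(n'-|\cJ|)=o(n)$, such that the following holds w.h.p. For all unit $a$, all $\delta$-full $S$ and all $r\in[n]$, the inequality
\begin{equation}\label{inc}
\|T_\cJ v\|^2\le C(n/r)^2\big(\|Bv\|^2+\|F_{a,S}v\|^2+e^{-2\delta n}\|v\|^2\big)
\end{equation}
holds for all $v$ in a subspace of codimension less than $r$.
\end{lemma}

\begin{proof}
We fix $z$; all bounds are uniform on $\DD$. Consider the $m=\lfloor n/L\rfloor$ disjoint strips of rows $E_iX_n$, $i=1,L+1,2L+1,\dots$. Let $i_1,\dots,i_m$ be an independent uniform ordering of their indices, and let $\cF_t=\sigma(i_s,E_{i_s}X_n:\ s\le t)$.

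\emph{The set $\cJ$.} Let $\mathcal B_j$ be the event that $m^{-1}\sum_s\Delta_{i_sj}^*\Delta_{i_sj}\ge\frac34\Lambda$ fails. By Lemma \ref{ergodic}, $\PP(\mathcal B_j)\to0$ uniformly in $j$. Put
$$
\cJ_t=\{j:\ \PP(\mathcal B_j\mid\cF_t)\le1/3\},\qquad\cJ=\bigcap_t\cJ_t .
$$
Doob's inequality gives $\PP\{j\notin\cJ\}\le3\PP(\mathcal B_j)$. Let $t_0=\lfloor m/(8C_0)\rfloor$. The index $i_{t+1}$ is uniform among the remaining ones, so for $t<2t_0$ and $j\in\cJ_t$,
\begin{equation}\label{fresh}
\EE\big[\Delta_{i_{t+1}j}^*\Delta_{i_{t+1}j}\,\big|\,\cF_t\big]\ge\tfrac23\cdot\tfrac34\Lambda-\tfrac tmC_0\Lambda\ge\tfrac14\Lambda .
\end{equation}

Fix $(a,S,r)$ and write $F=F_{a,S}$. For a constant $C_1=C_1(\delta)\ge1$ chosen below, put
$$
\Gamma_t=C_1F^*F+e^{-2\delta n}I+\sum_{s\le t}B_s^*B_s,\qquad B_s=E_{i_s}B .
$$
Call step $t+1$ \emph{influential} if $\Tr B_{t+1}\Gamma_t^{-1}B_{t+1}^*\ge1$. We count the influential steps with $t_0\le t<2t_0$ in two ways.

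\emph{Forward count.} Let $\lambda=C_2(n/r)^2$, with $C_2$ chosen below. Let $\mathcal A_t\in\cF_t$ be the event that the $r$-th largest eigenvalue of $T_{\cJ_t}\Gamma_t^{-1}T_{\cJ_t}^*$ exceeds $\lambda$. On $\mathcal A_t$ there is an $\cF_t$-measurable $n\times r$ matrix $V$ such that $T_{\cJ_t}V$ has orthonormal columns and $V^*\Gamma_tV\le\lambda^{-1}I$. The last inequality gives $\Gamma_t^{-1}\ge\lambda VV^*$.

We work conditionally on $\cF_t$, on the event $\mathcal A_t$. For $j\in\cJ_t$, put
$$
Y=\sqrt nB_{t+1}V,\qquad y_j=\Delta_{i_{t+1}j}E_jV,\qquad U_j=\Lambda^{1/2}E_jV .
$$
The move at $(i_{t+1},j)$ does not affect the revealed strips, so $(Y,Y+y_j)$ is exchangeable. We have $\sum_jU_j^*U_j=I_r$, and $y_j=\Delta_j'U_j$ with $\|\Delta_j'\|^2\le C_0$. Also $\EE\|y_j\|_2^2\ge\frac14\|U_j\|_2^2$ by \eqref{fresh}. Moreover
$$
\sum_j|\Tr y_jY^*|\le C\sqrt n\Big(\sum_j\|U_jY^*\|_2^2\Big)^{1/2}=C\sqrt n\,\|Y\|_2 .
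$$
Let $\theta>0$ and $p=\PP\{\|Y\|_2>\theta\}$. By exchangeability,
$$
\EE\big(\|Y+y_j\|_2^2-\|Y\|_2^2\big)\mathbf 1\{\|Y\|_2\le\theta,\ \|Y+y_j\|_2\le\theta\}=0 .
$$
The indicator vanishes with probability at most $2p$. Expanding the square and summing over $j$, we get $r/4-2pC_0r\le C\sqrt n\,\theta$. For $\theta=cr/\sqrt n$ with $c$ small, this gives $p\ge p_0:=1/(16C_0)$. Take $C_2=c^{-2}$, so that $\|Y\|_2>\theta$ makes the step influential. By Azuma's inequality, the probability that all the $\mathcal A_t$ hold and at most $p_0t_0/2$ steps are influential is at most $e^{-p_0^2t_0/8}$.

\emph{Backward count.} Condition on $B$, with $\|B\|_2^2\le Cn$. Let $K$ be the matrix obtained by stacking $B_1,\dots,B_{t+1}$, and let $\kappa$ be given by Lemma \ref{filter}. We have $K\Gamma_{t+1}^{-1}K^*\le I$. If $K^*w$ is orthogonal to the eigenvectors of $F^*F$ with eigenvalue at most $\kappa^2$, then $w^*K\Gamma_{t+1}^{-1}K^*w\le\|K^*w\|^2/(C_1\kappa^2)$. Such $w$ form a space of codimension at most $2\delta n$. For $C_1$ large we conclude that
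\begin{equation}\label{lever}
\sum_{s\le t+1}\Tr B_s\Gamma_{t+1}^{-1}B_s^*\le2\delta n+\frac{Cn}{C_1\kappa^2}\le3\delta n .
\end{equation}
With $\Xi=B_{t+1}\Gamma_t^{-1}B_{t+1}^*$, the last term of this sum equals $\Tr\Xi(I+\Xi)^{-1}$. It is at least $1/2$ if the step is influential. Given $i_{t+2},\dots,i_m$, the matrix $\Gamma_{t+1}$ is fixed and $i_{t+1}$ is uniform among $t+1$ values. By \eqref{lever}, the step is then influential with probability at most $6\delta n/t_0$, which is at most $p_0/4$ for small $\delta$. By Azuma's inequality in reversed time, more than $p_0t_0/2$ steps are influential with probability at most $e^{-p_0^2t_0/32}$.

\emph{Conclusion.} On the event $\|B\|_2^2\le Cn$, and up to probability $2e^{-cn}$, some $\mathcal A_t$ fails. Here $c$ does not depend on $\delta$. Since $\cJ\subset\cJ_t$ and $\sum_sB_s^*B_s\le B^*B$, this gives \eqref{inc} for the triple $(a,S,r)$. Let $a$ range over an $e^{-\delta n}$-net of the unit sphere, of size at most $(3e^{\delta n})^{2L}$. For small $\delta$ the number of triples is at most $e^{cn/2}$, and a union bound applies. The last term of \eqref{inc} allows us to pass from the net to all unit $a$.
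\end{proof}

The same proof applies to $B^*$, with $\tilde\Lambda=\EE\Delta_0\Delta_0^*$, and gives a set $\tilde\cJ$. From now on $\delta$ is a constant which works for both. Write $T=T_\cJ$, let $\tilde T$ be its counterpart, and put
$$
B_+=\begin{pmatrix}B\\T\end{pmatrix},\qquad \tilde B_+=\begin{pmatrix}B^*\\\tilde T\end{pmatrix}.
$$
Let $a_0,\tilde a_0$ be unit top eigenvectors of $\Lambda,\tilde\Lambda$. Then $\|T\|,\|\tilde T\|\le C$, and
\begin{equation}\label{Tlow}
T^*T\ge cF_{a_0,\cJ}^*F_{a_0,\cJ},\qquad \tilde T^*\tilde T\ge cF_{\tilde a_0,\tilde\cJ}^*F_{\tilde a_0,\tilde\cJ}.
\end{equation}
We shall bound the small singular values of $B$ by those of $B_+$ and $\tilde B_+$. The latter are controlled by the randomness of $z$.

\begin{lemma}\label{stack}
The conclusion of Theorem \ref{small} holds for $B_+$ and $\tilde B_+$. In particular, w.h.p.\ all their singular values are at least $e^{-\delta n/2}$.
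\end{lemma}

\begin{proof}
Fix $\gamma>0$. By \eqref{Tlow} and Lemma \ref{filter} there is $\kappa\in(0,1]$ such that, w.h.p., the spectral projection $P$ of $T^*T$ on $[0,\kappa^2]$ has rank $w\le2\gamma n$. Put $K=PB+\kappa(I-P)$. Then
$$
K^*K=B^*PB+\kappa^2(I-P)\le B_+^*B_+,\qquad \det K=\kappa^{n-w}\det B_P,
$$
where $B_P$ is the compression of $B$ to the range of $P$. If $w=0$ then $\ell(B_+,\kappa)=0$. Otherwise
\begin{align*}
\ell(B_+,\kappa)\le\ell(K,\kappa)&=-\log|\det(K/\kappa)|+\sum_k\log^+\frac{s_k(K)}\kappa\\
&\le-\log|\det B_P|+w\log\kappa+\tfrac12\log\det(I+\kappa^{-2}B^*PB)\\
&\le\log^+\frac1{|\det B_P|}+\frac w2\log\Big(1+\frac{\|B\|_2^2}w\Big).
\end{align*}
The last term is at most $\gamma n\log(1+C/\gamma)$ w.h.p. Since $P$ does not depend on $z$, $|\det B_P|$ is the modulus of a monic polynomial of degree $w$ in $z$. The first term therefore has mean at most $Cw$ over $\DD$. Apply Markov's inequality and let $\gamma\to0$.
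\end{proof}

\subsection{The moderately small singular values}
Put $N_+(\eta)=N(B_+,\eta)+N(\tilde B_+,\eta)$.

\begin{lemma}\label{middle}
Let $\eta_0\in(0,1/2)$. With probability at least $1-C\eta_0^{1/2}-o(1)$,
$$
N(B,\eta)\le N_+(C\eta^{1/32})+C\eta^{1/32}n\qquad\text{for all }\eta\in[n^{-1/4},\eta_0].
$$
\end{lemma}

\begin{proof}
Fix $\eta\in[n^{-1/4},1]$. Put $\Psi(B)=\log\det(B^*B+\eta^2)$ and
$$
H=\eta^2(B^*B+\eta^2)^{-1},\quad\tilde H=\eta^2(BB^*+\eta^2)^{-1},\quad K=(B^*B+\eta^2)^{-1}B^* .
$$
Since $\Psi(B)=\log\big|\det\left(\begin{smallmatrix}-\ii\eta&B\\B^*&-\ii\eta\end{smallmatrix}\right)\big|$, its third derivative is $O(\eta^{-3})$. Hence
$$
\Psi(B+D)-\Psi(B)=2\re\Tr KD-\re\Tr(KD)^2+\eta^{-2}\Tr HD^*\tilde HD+O(\eta^{-3}\|D\|_2^3).
$$
Take $D=n^{-1/2}E_i^*\Delta_{ij}E_j$, so that the left side has mean zero, and sum over $(i,j)$. We have $\sum_{i,j}\|E_jKE_i^*\|_2^2\le L^2\|K\|_2^2\le L^2n/\eta^2$. The first, second and last terms thus sum to $O(n/\eta)$, $O(\eta^{-2})$ and $O(\sqrt n/\eta^3)$. In the notation of Lemma \ref{dicho}, with $\alpha_i=E_i\tilde HE_i^*$ and $\beta_j=E_jHE_j^*$, we obtain
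$$
\EE\sum_{i,j}q_{ij}(\Delta_{ij})\le C\big(n^2\eta+n+n^{3/2}/\eta\big)\le Cn^2\eta .
$$
By Markov's inequality, the hypothesis of Lemma \ref{dicho} holds with $\tau=\eta^{1/4}$, except with probability $C\eta^{1/2}$. We sum this over the dyadic $\eta\in[n^{-1/4},2\eta_0]$; by monotonicity it is enough to treat these values. We also work on the events of Lemmas \ref{dicho} and \ref{incomp}.

Suppose that the alternative for $\beta$ holds; the other one is treated with $B^*$ in place of $B$. Then $\Tr FHF^*\le C\eta^{1/4}n$ for some $F=F_{a,S}$. The spectral projection $P$ of $B^*B$ on $[0,\eta^2]$ satisfies $P\le2H$. So $\|Fv\|^2\le\eta^{1/8}\|v\|^2$ on a subspace of codimension at most $C\eta^{1/8}n$ in the range of $P$. Intersect it with the subspace of Lemma \ref{incomp} for $r=\lceil\eta^{1/32}n\rceil$. We get a space of dimension at least $N(B,\eta)-C\eta^{1/32}n$ on which $\|B_+v\|^2\le C\eta^{1/16}\|v\|^2$.
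\end{proof}

\subsection{The smallest singular values}
We need two facts about polynomials. For $\sigma\in\{0,1\}^k$, let $\sigma^a$ be $\sigma$ with its $a$-th coordinate flipped.

\begin{lemma}\label{cube}
Fix $d$ and $\epsilon>0$. Let $\sigma\in\{0,1\}^k$ and $a\in[k]$ be independent and uniform. If $k$ is large, every complex polynomial $p$ of degree at most $d$ satisfies
$$
\PP\{|p(\sigma^a)-p(\sigma)|>\epsilon|p(\sigma)|\}\le\epsilon .
$$
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. Let $p_a=p|_{\sigma_a=1}-p|_{\sigma_a=0}$. It has degree less than $d$ and does not depend on $\sigma_a$. Fix $m$, draw independent uniform indices $a_1,\dots,a_m$, and let $\mathcal C$ be the subcube through $\sigma$ in these directions. Apply the induction hypothesis to each $p_{a_s}$ along each edge of $\mathcal C$. With probability tending to one as $k\to\infty$, the indices are distinct and there are constants $c_s$ such that $|p_{a_s}-c_s|\le|c_s|/10$ on $\mathcal C$.

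Condition on the indices and on such a $\mathcal C$. Then $\sigma$ is uniform in $\mathcal C$. Let $\mathcal S$ consist of the $\lceil\epsilon m/2\rceil$ values of $s$ with the largest $|c_s|$, and let $\gamma=\min_{\mathcal S}|c_s|$. Suppose that $\gamma>0$. After multiplying $p$ by $\ii$ if necessary, at least half of the $s\in\mathcal S$ satisfy $|\re c_s|\ge|c_s|/\sqrt2$. Fix the other coordinates. After reorienting the remaining ones, $\re p$ increases by at least $\gamma/2$ along every edge. The set $\{|p|\le2\gamma/\epsilon\}$ is then a union of at most $1+8/\epsilon$ antichains. By Sperner's theorem its probability is $O_\epsilon(m^{-1/2})$.

Outside this set, and everywhere if $\gamma=0$, all $s\notin\mathcal S$ satisfy $|p_{a_s}|\le\epsilon|p|$. Averaging over $s$, the probability in the statement is at most $\epsilon/2+O_\epsilon(m^{-1/2})+o(1)$ as $k\to\infty$. Take $m$ large.
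\end{proof}

\begin{lemma}\label{deriv}
Let $p$ be a polynomial of degree at most $d$ on $\C^q$, and let $y_1,\dots,y_m\in\C^q$. Suppose that $|p(\sum_{s\in S}y_s)|\le K$ for all $S\subset[m]$. Then the directional derivative satisfies $|\partial_{y_s}p(0)|\le C(d,q,m)K$ for all but $qd^2$ values of $s$.
\end{lemma}

\begin{proof}
This is clear for $d\le1$. For $d\ge2$, the $d$-th derivative of $p$ is a constant multilinear form. On vectors with distinct indices it is a finite difference, of modulus at most $2^dK$. Among the $y_s$, choose a basis of their span with maximal volume. By Cramer's rule, the other vectors have coordinates of modulus at most $1$ in this basis. Remove the basis and repeat, $d$ times in all. Each remaining vector now has $d$ bounded expansions, on disjoint sets of indices. The form is therefore at most $(2q)^dK$ on any $d$ remaining vectors, repetitions allowed. So the homogeneous part of degree $d$ is at most $C(d,q,m)K$ on their subset sums. Subtract this part from $p$ and use induction.
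\end{proof}

Let $R=B^{-1}$.

\begin{lemma}\label{insens}
Let $(i,j)$ be uniform in $[n']^2$. Uniformly in the deterministic vectors $x,y\in\C^n$,
$$
\PP\big\{|y^*RE_i^*\Delta_{ij}E_jRx|>n|y^*Rx|\big\}\longrightarrow0 .
$$
\end{lemma}

\begin{proof}
Fix $i$, $z$ and two integers $m\le k$. Let $j_1,\dots,j_k$ be independent and uniform, and put $Q_a=(i,j_a)+Q$.

Let $\gamma$ be the conditional law of $\omega_Q$ given $\omega_{Q^c}$. Let $\gamma_\rho$ be its conditional law given the sites of $Q^c$ within distance $\rho$ of $Q$. By (A-\ref{ac}), the law of $(\omega_Q,\omega_{Q^c})$ has a density with respect to the product of its marginals. Martingale convergence then gives $\epsilon_\rho=\EE\|\gamma-\gamma_\rho\|_{TV}\to0$.

W.h.p.\ the squares $Q_a$ are more than $\rho+2L$ apart. Reveal $\omega$ outside their union, then the contents of $Q_1,\dots,Q_k$, then their resampled contents. At each of these last $2k$ stages, the conditional law is on average within $\epsilon_\rho$ of a translate of $\gamma_\rho$, which depends only on the outside. Let $\rho\to\infty$ slowly with $n$. At the cost of $o(1)$ in total variation, we may suppose that, given the outside, the $k$ pairs of contents before and after the moves are independent and exchangeable.

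Swap these pairs according to a uniform $\sigma\in\{0,1\}^k$. This preserves their law. Conditionally on everything else, $B$ is now an affine function of $\sigma$, and flipping $\sigma_a$ adds $D_a=n^{-1/2}E_i^*\Delta_{ij_a}E_{j_a}$ to it. Let $p$ be either of
$$
p_1=\det B,\qquad p_2=-\det\begin{pmatrix}B&x\\y^*&0\end{pmatrix}.
$$
Only $L$ rows vary. If the other rows are linearly dependent, then $p\equiv0$. Otherwise $p$ is a constant times the determinant of the $L$ varying rows restricted to the kernel of the others. Thus $p$ is a polynomial of degree at most $L$ in $L^2$ affine forms of $B$.

Choose $m$ of the $k$ directions at random. By Lemma \ref{cube}, we have $|p|\le2^m|p(\sigma)|$ on the corresponding subcube through $\sigma$, with probability tending to one as $k\to\infty$. By Lemma \ref{deriv}, $|\partial_{D_a}p|\le C(m)|p|$ at $\sigma$ for all but $L^4$ of these directions. If this holds for both $p_1$ and $p_2$, and $B$ is invertible, then $y^*Rx=p_2/p_1$ satisfies
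$$
|y^*RD_aRx|=|\partial_{D_a}(p_2/p_1)|\le2C(m)|y^*Rx| .
$$
Let $n$ and then $k$ tend to infinity. The upper limit of the probability in the statement is at most $2L^4/m$, and $m$ is arbitrary.
\end{proof}

\begin{lemma}\label{deep}
W.h.p., $\|TR\tilde T^*\|\le Cn^7$, and $N(B,\eta)\le N_+(\eta^{1/4})$ for all $\eta\le n^{-15}$.
\end{lemma}

\begin{proof}
Use \eqref{inc} with $r=1$. Its last term can be absorbed, because $\|v\|^2\le e^{\delta n}(\|Bv\|^2+\|Tv\|^2)$ by Lemma \ref{stack}. So w.h.p., for all unit $a$, all $\delta$-full $S$ and all $u,v\in\C^n$,
\begin{equation}\label{vec}
\|Tv\|\le Cn(\|Bv\|+\|F_{a,S}v\|),\qquad\|\tilde Tu\|\le Cn(\|B^*u\|+\|F_{a,S}u\|).
\end{equation}
For $k,l\in[n']$, put
$$
x_k=E_k^*\tilde a_0,\quad y_l=E_l^*a_0,\quad v=Rx_k,\quad u=R^*y_l,\quad\rho_{lk}=|y_l^*Rx_k| .
$$
Let $\alpha_i=E_iuu^*E_i^*$ and $\beta_j=E_jvv^*E_j^*$, so that $q_{ij}(\Delta_{ij})=|y_l^*RE_i^*\Delta_{ij}E_jRx_k|^2$. By Lemma \ref{insens} and Markov's inequality, w.h.p.\ all but $\delta^2n^2$ pairs $(k,l)$ lie in $\tilde\cJ\times\cJ$ and satisfy the hypothesis of Lemma \ref{dicho} with $\tau=n\rho_{lk}$.

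For such a pair, one of $\|F_{a,S}u\|$ and $\|F_{a,S}v\|$ is at most $Cn\sqrt{\rho_{lk}}$, for some unit $a$ and $\delta$-full $S$. Also $\|Bv\|=\|B^*u\|=1$. By \eqref{Tlow} and \eqref{vec},
$$
\rho_{lk}\le C\min(\|Tv\|,\|\tilde Tu\|)\le Cn(1+n\sqrt{\rho_{lk}}),
$$
so $\rho_{lk}\le Cn^4$. Hence there is a $\delta$-full set $S'$ such that, for each $k\in S'$, this bound holds on a $\delta$-full set of $l$. The first inequality of \eqref{vec}, with $a=a_0$, gives $\|TRx_k\|\le Cn^{11/2}$ for $k\in S'$. For a unit vector $w$, the vector $u=R^*T^*w$ then satisfies $\|B^*u\|\le C$ and $\|F_{\tilde a_0,S'}u\|\le Cn^6$. The second inequality of \eqref{vec} gives $\|\tilde Tu\|\le Cn^7$, which is the first claim.

Let $W=(W_1\ W_2)$ and $\tilde W=(\tilde W_1\ \tilde W_2)$ be the pseudo-inverses of $B_+$ and $\tilde B_+$. From $W_1B+W_2T=I$ and $\tilde W_1B^*+\tilde W_2\tilde T=I$ we get
$$
R=W\begin{pmatrix}I\\TR\end{pmatrix},\qquad TR=\begin{pmatrix}T&TR\tilde T^*\end{pmatrix}\tilde W^* .
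$$
Remove from $W$, and then from $\tilde W$, the singular values larger than $\eta^{-1/4}$. This writes $R$ as a matrix of rank at most $N_+(\eta^{1/4})$ plus a matrix of norm at most $Cn^7\eta^{-1/2}$. This norm is less than $1/\eta$ when $\eta\le n^{-15}$ and $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Fix $\eta_0\in(0,1/2)$ and put $c=1/1920$. For $t\le n^{-15}$, use Lemma \ref{deep}. For $n^{-15}\le t\le\eta_0^{60}$, use $N(B,t)\le N(B,t^{1/60})$ and Lemma \ref{middle}. With probability at least $1-C\eta_0^{1/2}-o(1)$ we obtain
$$
N(B,t)\le N_+(Ct^c)+Ct^cn\qquad\text{for all }t\le\eta_0^{60}.
$$
Integrating against $dt/t$ gives, for $\eta\le\eta_0^{60}$,
$$
\ell(B,\eta)\le c^{-1}\big(\ell(B_+,C\eta^c)+\ell(\tilde B_+,C\eta^c)+C\eta^cn\big).
$$
Let $\eta\to0$ using Lemma \ref{stack}, and then let $\eta_0\to0$.
\end{proof}

\section{The limiting distribution of the eigenvalues}

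\begin{theo}[stationary entries, the eigenvalues]\label{main}
Assume (A-\ref{tail})--(A-\ref{ac}) and (A-\ref{toep}), and let $f$ be the spectral density of $X$. Then $\mu_{M_n}$ converges weakly in probability to the non-random probability measure
$$
\mu_{f,\psi}=\frac1{2\pi}\nabla^2V,\qquad V(z)=\int\log x\;\nu_{f,\psi-z}(dx),
$$
where $V$ is locally integrable and $\nabla^2$ is the distributional Laplacian. If $A_n=0$, the limit is rotation invariant. If moreover the entries are uncorrelated with unit variance, it is the uniform law on the unit disc.
\end{theo}

\begin{proof}
Put $V_n(z)=n^{-1}\log|\det(M_n-z)|$. For a smooth function $\phi$ supported in a disc $\DD$,
\begin{equation}\label{girko}
\int\phi\,d\mu_{M_n}=\frac1{2\pi}\int_\DD V_n\,\nabla^2\phi .
\end{equation}
Weyl's inequality gives $\EE\int|\lambda|^2\mu_{M_n}(d\lambda)\le n^{-1}\EE\|M_n\|_2^2\le C$. Hence the measures are tight, and $\EE\int_\DD V_n^2\le C$ by Jensen's inequality.

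Let $V_n^\eta(z)=\int\log\max(x,\eta)\,\nu_{M_n-z}(dx)$, and define $V^\eta$ in the same way from $\nu_{f,\psi-z}$. By Theorem \ref{sing} and the bound on second moments, $V_n^\eta(z)\to V^\eta(z)$ in probability for each $z$. As $\eta\to0$, $V^\eta$ decreases to $V$. This limit is finite a.e., because $V_n^\eta\ge V_n$ and $V_n$ is bounded in $L^2$. Since
$$
V_n^\eta(z)-V_n(z)=n^{-1}\ell(M_n-z,\eta),
$$
Theorem \ref{small} shows that $V_n(z)-V(z)\to0$ in probability when $z$ is uniform on $\DD$. The $L^2$ bound improves this to $\EE\int_\DD|V_n-V|\to0$. The convergence of $\mu_{M_n}$ now follows from \eqref{girko} and tightness.

If $\psi=0$, the equations of Theorem \ref{hln} for $\psi-z$ involve only $|z|$, so $V$ is radial. If also $f=1$, the limit is the same as for i.i.d.\ complex Gaussian entries, namely the circular law \cite{BC}.
\end{proof}

For a general $A_n$ there may be no limit, but the eigenvalues still depend only on the covariance. This extends the universality principle of \cite{TV}, in its form for convergence in probability.

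\begin{theo}[stationary entries, universality]\label{univ}
Let $X$ and $X'$ be two fields satisfying (A-\ref{tail})--(A-\ref{ac}), with the same covariance function. Under (A-\ref{hs}),
$$
\mu_{n^{-1/2}X_n+A_n}-\mu_{n^{-1/2}X_n'+A_n}\longrightarrow0\qquad\text{weakly in probability.}
$$
\end{theo}

\begin{proof}
We keep the notation of the previous proof, with primes for the second field. By Theorem \ref{sing}(2), $V_n^\eta(z)-V_n'^{\,\eta}(z)\to0$ in probability. Theorem \ref{small}, applied to both fields, and the $L^2$ bound give $\EE\int_\DD|V_n-V_n'|\to0$. We conclude by \eqref{girko} and tightness.
\end{proof}

\section{Remarks on the assumptions}
Theorems \ref{main} and \ref{univ} apply to the following fields, and to their non-constant square integrable local functions.
\begin{enumerate}
\item I.i.d.\ fields with any marginal. This covers the model \eqref{gauss} with $h$ of finite support and any i.i.d.\ innovations of finite variance.
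\item Stationary fields with countably many values and a finite range of dependence.
\item Stationary extremal Gibbs measures. Their tail is trivial \cite[Chapter 7]{Geo}, and their conditional laws have densities with respect to a fixed measure, which gives (A-\ref{ac}). Hard constraints are allowed. One example is the plus state of the planar Ising model at any positive temperature, including the critical one, where the covariance is not summable.
\item The Gaussian fields \eqref{gauss} for which $\Phi$ does not vanish. Their entries form a Riesz basis of their closed span, so the tail is trivial and the conditional laws are non-degenerate Gaussian laws.
\end{enumerate}

The zero-one law cannot be replaced by ergodicity. Let $(a_i)$ and $(b_j)$ be independent sequences of independent fair signs. The field $X(i,j)=a_ib_j$ is stationary and ergodic, and its entries are pairwise independent with unit variance. Yet $X_n$ has rank one, so $\mu_{n^{-1/2}X_n}\to\delta_0$.

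\end{document}
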